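# Convergence of the Sum-Product Algorithm implies optimal mixing of the Gibbs sampler on factor graphs of large girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the Sum-Product Algorithm (Loopy Belief Propagation) converges exponentially fast from all initial messages, then the Gibbs sampler mixes in $O(N\log N)$ steps, provided that the girth of the factor graph exceeds a constant independent of the number $N$ of variables. More precisely, the model satisfies a logarithmic Sobolev inequality with a constant independent of $N$. The result applies to arbitrary discrete factor graphs with bounded degrees and bounded positive factors, and extends to a class of factors containing zeros. It assumes nothing about the models obtained by clamping variables. Conversely, a uniform logarithmic Sobolev inequality on the covers of large girth forces the fixed point to be unique on every cover. For binary variables with pairwise interactions, of either sign and with any local evidence, this inequality is equivalent to uniform exponential convergence of the algorithm on covers.

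**Index Terms:** Sum-Product Algorithm, Loopy Belief Propagation, Gibbs sampling, factor graphs, convergence, mixing time, logarithmic Sobolev inequality

## I. Introduction

The Sum-Product Algorithm [2], or Loopy Belief Propagation (LBP), and the Gibbs sampler are two standard methods for inference in graphical models. Their weaknesses are complementary. LBP is fast, but its answer contains an error that further iterations do not remove. The Gibbs sampler is exact in the limit, but it may need exponential time.

Mooij and Kappen [1] gave spectral conditions under which LBP converges from all initial messages; related conditions appear in [3], [4]. They pointed out that little was known about what convergence means for the quality of inference, or about its relation to uniqueness of the fixed point [5]. A parallel belief in the theory of sampling holds that a locally tree-like model is easy whenever its tree recursion converges.

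This belief has been confirmed for particular models. The general criteria for rapid mixing, however, ask for much more than convergence: correlations must decay after an arbitrary set of variables has been clamped [7]–[9]. Convergence of LBP is not inherited by clamped models. For example, clamping can turn a weak constraint on many variables into a strong constraint on two [10].

In this work we show that convergence of LBP is enough. On every factor graph of sufficiently large constant girth, exponential convergence of LBP implies that the Gibbs sampler mixes in $O(N\log N)$ steps (Theorem 2). The true marginals can then be estimated to any accuracy in polynomial time. We also prove a converse (Theorems 4 and 5). It places rapid mixing between convergence of LBP and uniqueness of its fixed point, and gives an equivalence for binary pairwise models.

## II. Background

### A. Graphical model

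Consider $N$ discrete variables $x_i\in\mathcal X_i$ and the probability measure
$$P(x)=\frac1Z\prod_I\psi^I(x_I).\tag{1}$$
We identify the index $I$ of a factor with its set of variables, and write $N_i$ for the set of factors containing $i$. Except in Section IV-E, we assume
$$|\mathcal X_i|\le q,\qquad |I|\le\Delta,\qquad |N_i|\le\Delta,\qquad 1\le\psi^I\le B.\tag{2}$$

The *distance* between two variables is the least number of factor nodes on a path joining them. The *girth* is the least number of factor nodes on a cycle. If the girth exceeds $2n$, the ball of radius $n$ around any variable is a tree.

A *cover* of degree $n$ is obtained by taking $n$ copies of every node and replacing every edge by a perfect matching. The copies carry the original factors. Every factor graph has covers of arbitrarily large girth.

### B. Loopy Belief Propagation

We use messages from variables to factors, normalized as probability vectors and updated in parallel:
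$$\tilde\mu^{i\to I}(x_i)\propto\prod_{J\in N_i\setminus I}\ \sum_{x_{J\setminus i}}\psi^J(x_J)\prod_{j\in J\setminus i}\mu^{j\to J}(x_j).\tag{3}$$
For $\lambda\in(0,1)$, we call LBP *$(C,\lambda)$-convergent* if there is a fixed point $\mu_*$ such that, for all initial messages and all $t\ge0$,
$$\max_{i\to I}\|\mu_t^{i\to I}-\mu_*^{i\to I}\|_\infty\le C\lambda^t.\tag{4}$$
Initial messages may contain zeros.

Condition (4) holds with the same constants on all covers exactly when the influence of the boundary of the computation tree decays exponentially. This is the condition of Tatikonda and Jordan [3], with a rate. Each sufficient condition derived in [1] for positive factors implies it.

### C. Gibbs sampling

Let $Q_X$ denote conditional expectation given the variables outside the set $X$. One step of the Gibbs sampler resamples a uniformly chosen variable from its conditional distribution. Write $\operatorname{Ent}f=E[f\log f]-Ef\log Ef$. We say that $P$ satisfies the *logarithmic Sobolev inequality* $\mathrm{LSI}(K)$ if
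$$\operatorname{Ent}f\le K\sum_iE\big(\sqrt f-Q_i\sqrt f\big)^2\qquad\text{for all }f>0.\tag{5}$$
The standard bound $\operatorname{Var}\sqrt f\le\operatorname{Ent}f$ then gives
$$\operatorname{Ent}f\le K\sum_iE\operatorname{Ent}_if,\tag{6}$$
where $\operatorname{Ent}_i$ is taken over $x_i$ given the other variables.

By (6) and convexity, each step of the sampler multiplies the relative entropy with respect to $P$ by at most $1-1/(KN)$. The initial relative entropy is $O(N)$. By Pinsker's inequality, the total variation distance is therefore below $\epsilon$ after $O(N\log(N/\epsilon))$ steps, from any starting state.

## III. The basic tool

Our tool says that a measure satisfies (5) if it can be reached from a product measure, up to a small error, by running a well-behaved Markov chain for unit time. The chain may be strongly interacting. Only the error has to be small.

Let $x^{i,a}$ be $x$ with its $i$th coordinate replaced by $a$. For a function $F$, let $\delta_iF$ be the largest value of $|F(x^{i,a})-F(x)|$. For $i\ne j$, let $\delta_{ij}F$ be the largest value of
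$$|F(x^{i,a;\,j,e})-F(x^{i,a})-F(x^{j,e})+F(x)|.$$
Rates $c_l(x,a)$ define a generator $L=\sum_lL_l$, where
$$L_lF(x)=\sum_ac_l(x,a)\big(F(x^{l,a})-F(x)\big).$$
In $\delta_ic_l$ and $\delta_{ij}c_l$ we also maximize over $a$.

**Theorem 1.** For every $M$ there are $\varepsilon>0$ and $K<\infty$ with the following property. Let $w_s$, $s\in[0,1]$, be positive weights, with $w_0$ a product measure. Let the rates $c_l$ and the function $V_s$ depend continuously on $s$. Suppose that, for every $F$,
$$\frac d{ds}\sum_xw_sF=\sum_xw_s\,(L_sF+V_sF),\tag{7}$$
and that, for all $s$ and $i$,
$$|\mathcal X_i|\le M,\qquad M^{-1}\le c_i\le M,\qquad w_s(x^{i,a})\le Mw_s(x),\tag{8}$$
$$\sum_l\delta_ic_l\le M,\qquad\sum_l\delta_lc_i\le M,\qquad\sum_l\sum_{j\ne i}\delta_{ij}c_l\le M,\tag{9}$$
$$\delta_iV_s+\sum_{j\ne i}\delta_{ij}V_s\le\varepsilon.\tag{10}$$
Then the normalization of $w_1$ satisfies $\mathrm{LSI}(K)$.

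*Proof.* In this proof, $K$ denotes constants depending only on $M$.

*Step 1: removing $V$.* Solve $\partial_su_s=-(L_s+V_s)u_s$ with $u_1=1$. The solution is positive; put $W_s=\log u_s$. Appendix A shows that, for small $\varepsilon$,
$$\delta_iW_s+\sum_{j\ne i}\delta_{ij}W_s\le K\varepsilon\le1.\tag{11}$$
By (7), $\nu_s=w_su_s/\sum_xw_1$ is a probability measure, and $\frac d{ds}E_{\nu_s}F=E_{\nu_s}\tilde L_sF$. Here $\tilde L_s$ has rates
$$\tilde c_l(x,a)=c_l(x,a)\,e^{W_s(x^{l,a})-W_s(x)}.$$
These rates, and the ratios $\nu_s(x^{i,a})/\nu_s(x)$, lie in $[1/K,K]$. For $i\ne l$ we have $\delta_i\tilde c_l\le K(\delta_ic_l+\delta_{il}W_s)$, so this matrix has bounded row and column sums. We must prove (5) for $\nu_1$.

*Step 2: a commutation estimate.* Define
$$\Phi(p,p')=(\sqrt p-\sqrt{p'})^2,\qquad\Psi(p,p')=\frac{(p-p')^2}{\sqrt{pp'}}.$$
The function $\Phi$ is jointly convex. For a given $f>0$, abbreviate $\Phi(f(x),f(y))$ to $\Phi(x,y)$, and similarly for $\Psi$. For one of the measures $\nu=\nu_s$, put
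$$\mathcal H_i=\sum_aE_\nu\Phi(x,x^{i,a}),\qquad\mathcal H=\sum_i\mathcal H_i,\qquad\mathcal D=\sum_{i,a}E_\nu\Psi(x,x^{i,a}).$$
Up to constant factors, $\mathcal H$ is the sum on the right of (5).

Fix $i,a$, and write $x'=x^{i,a}$ and $H(x)=\Phi(x,x')$. For any generator $L$ as above, define
$$\Gamma_l^{i,a}=\Phi_1\,L_lf(x)+\Phi_2\,L_lf(x')-L_lH(x),$$
where $\Phi_1,\Phi_2$ are the partial derivatives of $\Phi$ at $(f(x),f(x'))$.

Suppose $l\ne i$. For a value $e$, put $y=x^{l,e}$, $y'=(x')^{l,e}$, $c=c_l(x,e)$, $c'=c_l(x',e)$ and $c_*=\min(c,c')$. We use the tangent inequality for $\Phi$ three times: with weight $c_*$ for the move to $(y,y')$, with weight $c-c_*$ for the move to $(y,x')$, and with weight $c'-c_*$ for the move to $(x,y')$. The contribution of $e$ to $\Gamma_l^{i,a}$ is thus at most
$$(c-c_*)\big[\Phi(y,x')-\Phi(y,y')\big]+(c'-c_*)\big[\Phi(x,y')-\Phi(x,x')\big].$$
Since $\sqrt\Phi$ satisfies the triangle inequality, this is at most
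$$2|c-c'|\,\big[2\Phi(x,x')+\Phi(x,y)+\Phi(x',y')\big].$$
Using $\nu(x)\le K\nu(x')$ for the last term, we obtain
$$\sum_aE_\nu\Gamma_l^{i,a}\le K\,\delta_ic_l\,(\mathcal H_i+\mathcal H_l)\qquad(l\ne i).\tag{12}$$

We also record that $|\log t|\le|\sqrt t-1/\sqrt t|$ implies
$$p'\log\frac{p'}p-p'+p\le(p'-p)\log\frac{p'}p\le\Psi(p,p').$$
Hence, for rates bounded by $K$,
$$E_\nu\big[L(f\log f)-(1+\log f)Lf\big]\le K\mathcal D.\tag{13}$$

*Step 3: the measure $\nu_0$.* Take $L=\sum_l(Q_l-\mathrm{Id})$, with conditional expectations under $\nu_0$, and let $f$ evolve by $\partial_tf=Lf$. Since $\nu_0$ is stationary, $\frac d{dt}\mathcal H=\sum_{i,a,l}E\,\Gamma_l^{i,a}$.

The rates satisfy $\delta_ic_l\le K\delta_{il}W_0$ for $i\ne l$. By (11) and (12), the terms with $l\ne i$ contribute at most $K\varepsilon\mathcal H$. For $l=i$ we have $E\,L_iH=0$. Writing $g=\sqrt{f(x)}$ and $g'=\sqrt{f(x')}$, the rest of $\Gamma_i^{i,a}$ equals
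$$(\Phi_1+\Phi_2)\,Q_if-\Phi=-\frac{(g-g')^2}{gg'}\,Q_if-\Phi\le-\frac\Psi K-\Phi,$$
because $Q_if\ge(g^2+g'^2)/K$.

For small $\varepsilon$ we get $\frac d{dt}\mathcal H\le-\mathcal D/K$. By (13), $-\frac d{dt}\operatorname{Ent}f\le K\mathcal D$. Integrating over $t\in[0,\infty)$ gives $\operatorname{Ent}_{\nu_0}f\le K\mathcal H$.

*Step 4: from $\nu_0$ to $\nu_1$.* Now take $L=\tilde L_s$. Solve $\partial_sf_s=-\tilde L_sf_s$ with $f_1=f$, and evaluate $\mathcal H(s)$ and $\mathcal D(s)$ at $(\nu_s,f_s)$. Then $\mathcal H'(s)=-\sum_{i,a,l}E\,\Gamma_l^{i,a}$. By (12), the terms with $l\ne i$ sum to at most $K\mathcal H$.

Consider $l=i$. If $x'=x$, then $\Gamma_i^{i,a}\le0$. Otherwise we examine the sum over the new value $e$ of $x_i$.

- Each term of $\Phi_1L_if(x)-L_iH(x)$ is nonpositive by convexity. The term $e=a$ equals $-\tilde c_i(x,a)(g-g')^2g'/g$.
- Each term of $\Phi_2L_if(x')$ is at most $K\Phi(x,x^{i,e})$ by convexity. The term $e=x_i$ equals $-\tilde c_i(x',x_i)(g-g')^2(1+g/g')$.

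Since $\Psi=(g-g')^2(g/g'+2+g'/g)$, we conclude that
$$\mathcal H'(s)\ge-K\mathcal H(s)+\mathcal D(s)/K.$$
Consequently $\mathcal H(0)+\int_0^1\mathcal D(s)\,ds\le K\mathcal H(1)$.

Finally, $E_{\nu_s}f_s$ is constant, and $\frac d{ds}\operatorname{Ent}_{\nu_s}f_s$ is the left side of (13). Together with Step 3, this yields
$$\operatorname{Ent}_{\nu_1}f\le\operatorname{Ent}_{\nu_0}f_0+K\int_0^1\mathcal D(s)\,ds\le K\mathcal H(1).\qquad\square$$

## IV. General case

Assume (2) and (4). We construct the weights and rates required by Theorem 1. From now on, $K$ and the constants in $O(\cdot)$ depend only on $\Delta,q,B,C,\lambda$.

### A. Reparameterization

The beliefs $b_I\propto\psi^I\prod_{i\in I}\mu_*^{i\to I}$ have consistent single-variable marginals $b_i$. Put $\phi^I=b_I/\prod_{i\in I}b_i$. Let $\mathbb E$ be expectation under the product measure $\prod_ib_i$, and let $\mathbb E_X$ average over the variables in $X$ only. The fixed point equations give
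$$P\propto\prod_ib_i\prod_I\phi^I,\qquad\mathbb E[\phi^I\mid x_i]=1\quad(i\in I).\tag{14}$$
All $b_i$ and $\phi^I$ lie in $[1/K,K]$, and $\phi^I=1$ for single-variable factors. Our interpolation is
$$\phi^I_s=1+s(\phi^I-1),\qquad w_s=\prod_ib_i\prod_I\phi_s^I.$$
In Sections IV-C and IV-D, $Q_X$ refers to $w_s$.

Write $v^{i\to I}\propto\mu^{i\to I}/\mu_*^{i\to I}$, normalized by $\mathbb Ev^{i\to I}=1$. Then (3) becomes
$$\tilde v^{i\to I}\propto\prod_{J\in N_i\setminus I}\mathbb E\Big[\phi^J\prod_{j\in J\setminus i}v^{j\to J}\Bigm|x_i\Big],\tag{15}$$
and (4) becomes
$$\|v_t^{i\to I}-1\|_\infty\le K\lambda^t.\tag{16}$$

### B. Convergence implies summable path weights

For distinct $i,j\in J$, define $A_{iJj}:L^2(b_j)\to L^2(b_i)$ by
$$A_{iJj}\,y=\mathbb E[(\phi^J-1)\,y(x_j)\mid x_i].$$
This operator has norm at most 1, annihilates constants, and has adjoint $A_{jJi}$.

A *path* of length $|\gamma|=k$ is a sequence $\gamma=(i_0,I_1,i_1,\dots,I_k,i_k)$ in which $i_{t-1},i_t$ are distinct elements of $I_t$, and $I_t\ne I_{t+1}$. We write $A_t=A_{i_{t-1}I_ti_t}$ and $A_\gamma=A_1\cdots A_k$.

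In the coordinates $y=v-1$, the Jacobian $\mathcal J$ of (15) at the fixed point is
$$(\mathcal Jy)^{i\to I}=\sum_{J\in N_i\setminus I}\sum_{j\in J\setminus i}A_{iJj}\,y^{j\to J}.$$
We use the norm $\|y\|=\max_{i\to I}\|y^{i\to I}\|_{L^2(b_i)}$.

**Lemma 1.** Let $a_k$ be the supremum of $\|\mathcal J^k\|$ over all models satisfying (2) and (4). Then $a_k$ tends to zero exponentially fast.

*Proof.* The sequence is finite and submultiplicative, so $\Lambda=\lim a_k^{1/k}$ exists. Suppose $\Lambda\ge1$. Choose $\Lambda_1\in(\Lambda,\Lambda/\sqrt\lambda)$ and $K_1$ with $a_j\le K_1\Lambda_1^j$ for all $j$.

For large $k$, start (15) from any $y_0$ of norm $\zeta=\lambda^{k/2}\Lambda_1^{-k}$. Near the fixed point, the update is $y\mapsto\mathcal Jy+O(\|y\|^2)$. Induction on $j\le k$ gives $\|y_j\|\le2K_1\zeta\Lambda_1^j$ and
$$\|y_j-\mathcal J^jy_0\|\le K\sum_{l<j}\Lambda_1^{j-1-l}(\zeta\Lambda_1^l)^2\le K\zeta^2\Lambda_1^{2j}.$$
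The induction closes because $\zeta\Lambda_1^k=\lambda^{k/2}$ is small. Combining the case $j=k$ with (16), we get $\zeta a_k\le K\lambda^k$. Hence $\Lambda\le\sqrt\lambda\,\Lambda_1<\Lambda$, a contradiction. $\square$

If the girth exceeds $2k$, distinct paths of length $k$ from $i$ end at distinct variables. The inputs to $(\mathcal J^ky)^{i\to I}$ can then be chosen independently. For a unit vector $e$, aligning the input of each path with $A_\gamma^*e$ shows that $\sum_\gamma\|A_\gamma^*e\|\le a_k$, where the sum is over paths from $i$ with $I_1\ne I$.

Summing over an orthonormal basis gives $\sum_\gamma\|A_\gamma\|\le qa_k$. To include all paths from $i$, split off their first step; the bound becomes $\Delta^2qa_{k-1}$. We can therefore fix $k_0$ such that, when the girth exceeds $2k_0$,
$$\sum_{\gamma:\ i_0=i,\ |\gamma|=k_0}\|A_\gamma\|\le\tfrac14\qquad\text{for all }i.\tag{17}$$

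We need a version of (17) that tolerates perturbations. For $\eta\in(0,1)$, define
$$\omega(\gamma)=\sup\big\{\|S_1\cdots S_k\|:\ \|S_t-s_tA_t\|\le\eta\text{ for some }s_t\in[0,1],\ 1\le t\le k\big\}.$$
Fix $\eta$ so small that (17) holds with $\omega(\gamma)$ in place of $\|A_\gamma\|$ and $\frac12$ in place of $\frac14$.

The weight $\omega$ is submultiplicative under concatenation and invariant under reversal. With $\theta=2^{-1/k_0}$, the paths of length $k$ starting at $i$ thus have total weight at most $K\theta^k$. Splitting a path at a visit to $i$ gives
$$\sum_{|\gamma|=k,\ \gamma\text{ visits }i}\omega(\gamma)\le Kk\theta^k.\tag{18}$$

### C. Expansion along paths

We now expand $\partial_s\log w_s$ as a sum over paths of length at most $R$. A second constant $r$ will be the thickness of a tube around each path. We assume that the girth exceeds $2(R+r+k_0+2)$, so that all neighborhoods used below are trees.

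Order the variables and the factors arbitrarily. For distinct $i,j\in I$, let $S=\{l\in I\setminus i:l<j\}$ and put
$$\phi_{iIj}=\mathbb E_S\phi^I-\mathbb E_{S\cup j}\phi^I.$$
By (14),
$$\sum_{j\in I\setminus i}\phi_{iIj}=\phi^I-1,\qquad\mathbb E_j\phi_{iIj}=0,\qquad\mathbb E[\phi_{iIj}\mid x_i,x_j]=\mathbb E[\phi^I-1\mid x_i,x_j].\tag{19}$$

In the rest of this section, sums run over paths for which $i_0$ is the least variable of $I_1$. Call a factor $J$ *deleted by* $\gamma$ if, for some $2\le t\le k$, we have $J\in N_{i_{t-1}}\setminus I_{t-1}$ and $J<I_t$. Define
$$\sigma_\gamma=s^{k-1}\prod_{t=1}^k\phi_{i_{t-1}I_ti_t}\prod_{\substack{J\text{ not on }\gamma\\ J\text{ not deleted}}}\phi_s^J,\qquad\rho_\gamma=\frac{\sigma_\gamma}{\prod_J\phi^J_s}.$$
The first identity in (19) gives
$$\partial_s\log w_s=\sum_{|\gamma|=1}\rho_\gamma.\tag{20}$$

Write $\gamma'\succ\gamma$ if $\gamma'$ extends $\gamma$ by one step.

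**Lemma 2.** For $k=|\gamma|<R$, we have $Q_{i_k}\big(\rho_\gamma-\sum_{\gamma'\succ\gamma}\rho_{\gamma'}\big)=0$.

*Proof.* With $J,J'$ ranging over $N_{i_k}\setminus I_k$,
$$\prod_J\phi^J_s=1+\sum_Js(\phi^J-1)\prod_{J'>J}\phi_s^{J'}.$$
Expand each $\phi^J-1$ by (19). This shows that $\sigma_\gamma-\sum_{\gamma'\succ\gamma}\sigma_{\gamma'}$ is obtained from $\sigma_\gamma$ by removing all factors in $N_{i_k}\setminus I_k$. The only remaining factor that involves $x_{i_k}$ is $\phi_{i_{k-1}I_ki_k}$, and $\mathbb E_{i_k}$ annihilates it. $\square$

The functions $\rho_\gamma$ need not be small. They become small after averaging over a tube. Let $U_\gamma=I_1\cup\dots\cup I_k$, and let $X_\gamma^m$ be the set of variables within distance $m$ of $U_\gamma$. Put
$$h_\gamma=Q_{X_\gamma^r}\rho_\gamma.$$
This is a function of the variables in $X_\gamma^{r+1}$.

**Lemma 3.** There is $r\ge1$, depending only on $\Delta,q,B,C,\lambda$, such that $\|h_\gamma\|_\infty\le2\omega(\gamma)$ for all $s$ and all $|\gamma|\le R$.

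*Proof.* Put $X=X_\gamma^r$. We have $h_\gamma=\mathbb E_X\sigma_\gamma/\mathbb E_X\prod_J\phi_s^J$, and the factors not meeting $X$ cancel. The remaining factors form a tree. It consists of the path and of side branches, whose variables at distance $r+1$ from $U_\gamma$ are fixed.

Let $J$ be a factor that is not on the path and contains some $l\in U_\gamma$. For $j\in J\setminus l$, let $m_j(x_j)$ be the product of all factors beyond $j$, averaged over the free variables beyond $j$. We claim that
$$\|m_j/\mathbb Em_j-1\|_\infty\le K\lambda^r.\tag{21}$$

Expand every $\phi_s$ in $m_j$ as $(1-s)\cdot1+s\phi$. This writes $m_j$ as a nonnegative combination of messages on trees in which each factor is either $\phi$ or $1$. A factor equal to $1$ sends a constant message. So does the factor $\phi$, if all initial messages beyond it are at the fixed point.

Each term is therefore a multiple of $v_r^{j\to J}$ for LBP on the original model, with initial messages that are point masses or fixed point messages. These initial messages can be prescribed independently, because the branch is a tree. Now (16) gives (21).

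Divide the numerator and the denominator of $h_\gamma$ by all the numbers $\mathbb Em_j$. A side branch through a deleted factor then contributes exactly 1. Any other side branch contributes $1+O(\lambda^r)$, by (21) and $\mathbb E[\phi_s^J\mid x_l]=1$. Hence
$$h_\gamma=\frac{\mathbb E\big[s^{k-1}\prod_t\phi_{i_{t-1}I_ti_t}\prod_{l\in U_\gamma}\xi_l(x_l)\big]}{\mathbb E\big[\prod_t\phi_s^{I_t}\prod_{l\in U_\gamma}\xi'_l(x_l)\big]},\qquad\xi_l,\ \xi_l'=1+O(\lambda^r).$$

Since $\mathbb E\prod_t\phi_s^{I_t}=1$, the denominator is at least $(1-K\lambda^r)^{\Delta k}$. By the last identity in (19), the numerator equals $\langle\xi_{i_0},S_1\cdots S_k1\rangle$, where
$$S_t=s_tA_t+O(\lambda^r),\qquad s_1=1,\qquad s_t=s\quad(t\ge2).$$
Multiplying each $S_t$ by $(1-K\lambda^r)^{-\Delta}$ preserves this form. Choose $r$ so that the error term has norm at most $\eta$ and $\|\xi_{i_0}\|_\infty\le2$. $\square$

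We now fix $r$. Constants may henceforth depend on $r$, but never on $R$.

### D. Sufficient conditions for rapid mixing

Let $R\ge2$, and put $T_\gamma=X_\gamma^{r+1}$ and $Y_\gamma=X_\gamma^{r+2}$. Define
$$g_\gamma=\rho_\gamma-\sum_{\gamma'\succ\gamma}h_{\gamma'}\quad(|\gamma|=1),\qquad g_\gamma=h_\gamma-\sum_{\gamma'\succ\gamma}h_{\gamma'}\quad(1<|\gamma|<R).$$
Then (20) telescopes to
$$\partial_s\log w_s=\sum_{|\gamma|<R}g_\gamma+V_s,\qquad V_s=\sum_{|\gamma|=R}h_\gamma.\tag{22}$$

The function $g_\gamma$ depends only on the variables in $Y_\gamma$. By Lemma 2 and the tower property, $Q_{T_\gamma}g_\gamma=0$. By Lemma 3, $\|g_\gamma\|_\infty\le K\omega(\gamma)$; for $|\gamma|=1$ we also use $\omega(\gamma)\ge\eta$. Moreover, (18) gives
$$|Y_\gamma|\le K|\gamma|,\qquad\sum_{|\gamma|=k,\ i\in Y_\gamma}\omega(\gamma)\le Kk\theta^k.\tag{23}$$

A tube is essentially one-dimensional, and this lets us express $g_\gamma$ through single-variable updates.

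**Lemma 4.** There is a function $\chi_\gamma$ of the variables in $Y_\gamma$, continuous in $s$, such that
$$g_\gamma=\sum_{l\in T_\gamma}(\chi_\gamma-Q_l\chi_\gamma),\qquad\|\chi_\gamma\|_\infty\le K|\gamma|^2\omega(\gamma).$$

*Proof.* See Appendix B. $\square$

Put
$$G_l=\sum_{\gamma:\ |\gamma|<R,\ l\in T_\gamma}(\chi_\gamma-Q_l\chi_\gamma).$$
Then $Q_lG_l=0$ and $\partial_s\log w_s=\sum_lG_l+V_s$. By (23), there is a constant $m\le K$ with $\|G_l\|_\infty\le m-1$ for all $l$ and $s$. Take the rates
$$c_l(x,a)=\big(m-G_l(x)\big)\,w_s(a\mid x_{\setminus l}),$$
where $w_s(a\mid x_{\setminus l})$ is the conditional probability of $x_l=a$.

For these rates $L_lF=(m-G_l)(Q_lF-F)$. Since $Q_lG_l=0$, we get $\sum_xw_sL_lF=\sum_xw_sG_lF$. This proves (7), and (8) is immediate.

The rate $c_l$ is a sum of two kinds of terms. One bounded term depends only on $l$ and its neighbors. For each $\gamma$ with $l\in T_\gamma$, there is a term of size at most $2\|\chi_\gamma\|_\infty$ depending only on $Y_\gamma$. Each of the three sums in (9) is therefore at most
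$$K+K\sum_{\gamma:\ i\in Y_\gamma}|Y_\gamma|^2\|\chi_\gamma\|_\infty\le K+K\sum_{k\ge1}k^5\theta^k.$$
Thus (8) and (9) hold with a constant $M$ that does not depend on $R$. On the other hand,
$$\delta_iV_s+\sum_{j\ne i}\delta_{ij}V_s\le K\sum_{|\gamma|=R,\ i\in Y_\gamma}|Y_\gamma|\,\omega(\gamma)\le KR^2\theta^R.$$
Choose $R$ so that the right side is below the $\varepsilon$ that Theorem 1 assigns to $M$. We have established our main result.

**Theorem 2.** For all $\Delta,q,B,C$ and $\lambda\in(0,1)$ there are $g_0$ and $K$ with the following property. If a model satisfies (2), has girth at least $g_0$, and LBP on it is $(C,\lambda)$-convergent, then it satisfies $\mathrm{LSI}(K)$. In particular, from every starting state, the Gibbs sampler is within total variation distance $\epsilon$ of $P$ after $O(N\log(N/\epsilon))$ steps. $\square$

### E. Factors containing zeros

Suppose that each variable has a distinguished value $0$, and that each factor can be written as
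$$\psi^I(x_I)=\sum_{y_I\in\mathcal Y_I}\prod_{i\in I}f^{I,i}(y_I,x_i).\tag{24}$$
We require $|\mathcal Y_I|\le q$, that $f^{I,i}$ take values in $\{0\}\cup[1,B]$, and that $f^{I,i}(y_I,0)\ne0$ for all $y_I$. We keep the bounds on alphabets and degrees in (2). In (4), we consider only initial messages that give positive mass to $0$.

**Theorem 3.** Theorem 2 holds for factors of the form (24), with the sampler started in any state of positive probability.

*Proof.* Consider the joint measure of $(x,y)$ defined by (24). The marginal of $y$ is a model on the same bipartite graph, with the roles of the nodes exchanged. Its factors $\sum_{x_i}\prod_{I\in N_i}f^{I,i}(y_I,x_i)$ lie in $[1,qB^\Delta]$. Its LBP update is $\tilde m^{I\to i}(y_I)\propto\prod_{j\in I\setminus i}\sum_{x_j}f^{I,j}(y_I,x_j)\mu^{j\to I}(x_j)$, where
$$\mu^{j\to I}(x_j)\propto\prod_{J\in N_j\setminus I}\sum_{y_J}f^{J,j}(y_J,x_j)\,m^{J\to j}(y_J).$$
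These $\mu$ evolve by (3) and satisfy $\mu(0)\ge1/K$. On that set, $\tilde m$ is a Lipschitz function of $\mu$. Hence LBP for the $y$-model is $(K,\lambda)$-convergent, and Theorem 2 gives (6) for $y$.

For $F=F(x)>0$, write $\bar F=E[F\mid y]$. Then $\operatorname{Ent}F=E\operatorname{Ent}(F\mid y)+\operatorname{Ent}\bar F$. Given $y$, the $x_i$ are independent. Since further conditioning decreases expected entropy, the first term is at most $\sum_iE\operatorname{Ent}_iF$.

The second term is at most $K\sum_IE\operatorname{Ent}(\bar F\mid y_{\setminus I})$. Given $y_{\setminus I}$, the variables $x_{\setminus I}$ are independent of $(y_I,x_I)$. Convexity of entropy therefore gives
$$E\operatorname{Ent}(\bar F\mid y_{\setminus I})\le E\operatorname{Ent}(F\mid y_{\setminus I},x_{\setminus I})\le E\operatorname{Ent}(F\mid x_{\setminus I}).$$

Every conditional measure now involved has boundedly many states, each of probability at least $1/K$. Its states are connected by single-variable changes, because setting a variable to $0$ preserves positive probability. It therefore satisfies $\mathrm{LSI}(K)$. Summing these inequalities proves (5). $\square$

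An example is the constraint that $d$ binary variables are not all equal to 1, which defines independent sets in hypergraphs. Indeed,
$$1-\prod_ix_i=\sum_i(1-x_i)\int_0^1\prod_{j\ne i}\big(1-t(1-x_j)\big)\,dt.$$
Gaussian quadrature replaces the integral by a finite sum with positive weights and nodes in $(0,1)$. After rescaling, this has the form (24).

### F. Special cases

Call a model *homogeneous* if every variable has the same positive local evidence and lies in $\Delta$ copies of one symmetric factor of arity $d$. We allow this factor to be positive or to be the hypergraph constraint above. By Brouwer's theorem, there is a fixed point that is the same on all edges. All operators $A_{iJj}$ then equal one operator $A$.

**Corollary 1.** Suppose that a homogeneous model has a unique Gibbs measure on the infinite tree, and that $(\Delta-1)(d-1)\|A\|<1$. Then the Gibbs sampler mixes in $O(N\log N)$ steps on all its factor graphs of sufficiently large constant girth.

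*Proof.* By compactness, uniqueness makes the root marginal converge uniformly over boundary conditions [11]. Initial messages are mixtures of boundary conditions. If the branch through $I$ is initialized at the fixed point, the marginal at $i$ is $b_iv_t^{i\to I}$. Hence $v_t\to1$ uniformly over initial messages and graphs.

Near $v=1$, the update (15) is a contraction, because $\|\mathcal J\|\le(\Delta-1)(d-1)\|A\|<1$. This gives (4) with constants independent of the graph. Apply Theorem 2 or Theorem 3. $\square$

For the antiferromagnetic Potts model, the pair factor equals $p\in(0,1)$ on equal values and 1 otherwise. Wu, Xu and Yang [12] proved that its Gibbs measure on the $\Delta$-regular tree is unique for $\max\{0,1-q/\Delta\}<p<1$.

**Corollary 2.** For every $p$ in this range, the Gibbs sampler for the $q$-state antiferromagnetic Potts model mixes in $O(N\log N)$ steps on all graphs of maximum degree $\Delta$ and sufficiently large constant girth.

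*Proof.* Here $\|A\|=(1-p)/(q-1+p)$, so $(\Delta-1)\|A\|<1$ is equivalent to $p>1-q/\Delta$. The fixed point is uniform. A missing branch thus sends the same message as a branch initialized at the fixed point, and (4) passes from the regular tree to every graph of maximum degree $\Delta$. $\square$

## V. The converse

Fix a finite model $G$ with positive factors. In this section constants may depend on $G$. Consider three properties:

- **(a)** There are $C$ and $\lambda<1$ such that LBP is $(C,\lambda)$-convergent on every cover of $G$.
- **(b)** There are $g_0$ and $K$ such that every cover of girth at least $g_0$ satisfies $\mathrm{LSI}(K)$.
- **(c)** LBP has a unique fixed point on every cover of $G$.

Theorem 2 shows that (a) implies (b).

### A. Rapid mixing implies uniqueness of the fixed point

Run the Gibbs sampler $X_t$ in continuous time, resampling each variable at rate 1. A discrepancy can travel distance $k$ only through $k$ successive updates along a path. The probability that one reaches a given variable by time $t$ is thus at most
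$$(e\Delta^2t/k)^k.\tag{25}$$

**Lemma 5.** Assume (b), and consider a cover of degree $n$ and girth at least $g_0$. Let $F$ count the copies of a given node of $G$ on which the configuration takes a given value. Then, for all starting states $x,x'$,
$$|E_xF(X_t)-E_{x'}F(X_t)|\le K'ne^{-t/K'},$$
where $K'$ does not depend on the cover.

*Proof.* By (6), the relative entropy of $X_t$ with respect to $P$ is at most $K'ne^{-t/K}$. For $|z|\le1$, inequality (5) gives $\operatorname{Ent}e^{zF}\le K'nz^2Ee^{zF}$. Herbst's argument turns this into $\log Ee^{z(F-EF)}\le K'nz^2$. The variational formula for relative entropy now yields
$$z\big(E_xF(X_t)-EF\big)\le K'n\,(e^{-t/K}+z^2).$$
Take $z=\pm e^{-t/(2K)}$. $\square$

**Theorem 4.** Property (b) implies property (c).

*Proof.* Suppose that some cover, which we rename $G$, has two fixed points. The beliefs $b_I$ determine the messages, so $b_I(a)\ne b_I'(a)$ for some $I$ and $a$. Each fixed point defines a Markov chain on the universal covering tree. This chain is a Gibbs measure, and hence is stationary for the sampler.

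Approximate the beliefs $b\otimes b'$ by consistent rational beliefs, and let $n$ be a large multiple of their denominators. Label the $n$ copies of each node by pairs of values with these frequencies. Along each edge of $G$, choose a uniformly random matching that respects the labels. This produces a cover with two configurations $x,x'$.

Fix $k$. As the approximation improves and $n\to\infty$, the labeled computation tree of depth $k$ at a random copy of $I$ converges in law to the product of the two Markov chains. We pass to a further cover of large girth and lift the labels, which does not change this law.

Let $F$ count the copies of $I$ with value $a$. Fix $t$ and take $k$ large. By (25) and stationarity, the average of $E_xF(X_t)-E_{x'}F(X_t)$, divided by the degree of the cover, is arbitrarily close to $b_I(a)-b_I'(a)$. For large $t$ this contradicts Lemma 5. $\square$

For example, if $0<p<1-q/\Delta$, LBP for the Potts model has several fixed points on bipartite $\Delta$-regular graphs [13]. The uniform logarithmic Sobolev inequality behind Corollary 2 therefore fails below the threshold.

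### B. Special case: binary variables with pairwise interactions

Let $x_i=\pm1$ and $P\propto\exp\big(\sum J_{ij}x_ix_j+\sum\theta_ix_i\big)$, with arbitrary $J_{ij}\ne0$ and $\theta_i$. Define a double cover $\hat G$ with variables $(i,\sigma)$, $\sigma=\pm1$, by joining $(i,\sigma)$ to $(j,\sigma\operatorname{sgn}J_{ij})$. Multiplying the variable at $(i,\sigma)$ by $\sigma$ makes all couplings of $\hat G$ positive. Consider the property:

- **(d)** LBP has a unique fixed point on $\hat G$, and the Jacobian at this point has spectral radius less than 1.

**Theorem 5.** For binary variables with pairwise interactions, (a), (b) and (d) are equivalent.

*Proof.* The models $G$ and $\hat G$ have the same computation trees, up to relabeling of values. On $\hat G$ and its covers, both LBP and the sampler are monotone. Every message at time $k$ thus lies between the two messages produced by the all-plus and all-minus boundaries at depth $k$. Property (a) is equivalent to exponential decay of the gap between these two messages.

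Property (a) implies (d) by Lemma 1. Assume (d). The all-plus and all-minus trajectories on $\hat G$ converge monotonically to fixed points, and hence to the same one. By linear stability they converge exponentially fast, which gives (a).

It remains to derive (a) from (b). Let $m_i^\pm(t)$ be the mean at time $t$ of a copy of the variable $i$ of $\hat G$, for the sampler on the covering tree started from all $\pm1$. Apply Lemma 5 to covers of $\hat G$ whose girth tends to infinity. By (25),
$$m_i^+(t)-m_i^-(t)\le K'e^{-t/K'}.$$

Let $m_{i,k}^\pm$ be the equilibrium mean at the center of a ball of radius $k$ with $\pm1$ boundary. Take $t=k/(e^2\Delta^2)$. Monotonicity and (25) give
$$m_{i,k}^+\le m_i^+(t)+2e^{-k},\qquad m_{i,k}^-\ge m_i^-(t)-2e^{-k}.$$
So $m_{i,k}^+-m_{i,k}^-$ decays exponentially.

The log-odds at the center is bounded, and equals the local evidence plus the sum of the log-odds of the incoming messages. Each of these increases with the boundary. The gap of every message therefore decays exponentially, which is (a). $\square$

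## VI. Comparison with other work

### A. Comparison with work on convergence of LBP

Tatikonda and Jordan [3] derived convergence of LBP from uniqueness on the computation tree, and obtained testable criteria through Dobrushin's condition. The conditions in [1] and [4] are also sufficient conditions for convergence. Theorem 2 takes convergence as its hypothesis, so it applies to all these criteria and to any later criterion that gives (4).

Theorem 4 relates mixing to the uniqueness question studied by Heskes [5]. The equivalence of (a) and (d) is an elementary consequence of monotonicity. The new content of Theorem 5 is their equivalence with (b).

### B. Comparison with work of Chen, Liu, Mani and Moitra

The closest general result known to us is in [9]. It derives $O(N\log N)$ mixing at large constant girth from strong spatial mixing and decay of total influence on trees. Both hypotheses concern all clampings, as does the spectral independence method on which that proof rests [7], [8]. Theorem 2 needs only the unclamped recursion, and allows inhomogeneous factors of higher arity.

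The distinction matters for hypergraph independent sets. There, strong spatial mixing fails at degrees far below the tree uniqueness threshold [10]. Hermon, Sly and Zhang [14] reached the order of that threshold on random regular hypergraphs, up to a constant factor. At large girth, Corollary 1 covers every parameter for which uniqueness holds and the fixed point is strictly stable.

### C. Comparison with results for particular models

Tree uniqueness is known to govern sampling for the hard-core model [6]–[8] and the ferromagnetic Ising model [15], without a girth assumption. Blanca, Gheissari, Park and Zhang [16] recently treated the ferromagnetic Potts model throughout its uniqueness regime. Chen and Liu [17] give a criterion on the interaction matrix that works already at girth five.

These results need weaker assumptions on the graph than ours, but use additional structure of the interaction. For general interactions, Sly [18] showed that uniqueness on the regular tree need not imply uniqueness on other graphs of the same degree.

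### D. Origin of the techniques

The reparameterization (14) is due to Wainwright, Jaakkola and Willsky [19], and underlies the loop series [20]. The ordered telescoping in Lemma 2 resembles Weitz's recursion [6], with fixed point messages in place of clamped values.

Transporting functional inequalities along a flow is an idea from the continuous setting [21], [22]. Step 1 of Theorem 1 is a Doob transform, and Step 2 uses coupled rates in the manner of Conforti [23]. Step 3 reproves a high-temperature inequality of the kind established by Stroock and Zegarliński [24]. Appendix B uses the cut-width argument of [25].

In Section V we use the realization of beliefs on covers [26], the removal of signs by a double cover (compare [27]), and the monotone comparison of dynamics with spatial mixing from [28].

## VII. Discussion

We have shown that on factor graphs of large girth, exponential convergence of LBP certifies optimal mixing of the Gibbs sampler. For binary pairwise models the two properties coincide when they are required uniformly on covers. The proof never needs a clamped model to have decaying correlations. It weakens the factors in a way that preserves the fixed point, and corrects the resulting change in the measure along paths whose total weight is controlled by convergence of LBP.

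Several limitations remain. The girth $g_0$ is not explicit, because Lemma 1 is proved by contradiction. The theorem does not cover critical models, where convergence is slower than exponential. Zeros are allowed only in the form (24), which excludes proper colorings. Finally, for larger alphabets we have proved (a) $\Rightarrow$ (b) $\Rightarrow$ (c), and we do not know whether (b) implies (a).

## Appendix A: Proof of (11)

In the reversed time $\tau=1-s$, we have $W=0$ at $\tau=0$, and
$$\partial_\tau W=V+\sum_{l,a}c_l(x,a)\big(e^{d(x)}-1\big),\qquad d(x)=W(x^{l,a})-W(x).$$
Put $\alpha=\max_i\delta_iW$ and $\beta=\max_i\sum_{j\ne i}\delta_{ij}W$. We work on the initial interval where $\alpha+\beta\le1$. Each $\delta_iW$ and $\delta_{ij}W$ is a maximum of finitely many differentiable functions of $\tau$. Its right derivative $D^+$ can thus be bounded by differentiating at the maximizers.

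*First differences.* Let $x,x'$ differ only at $i$, with $W(x')-W(x)=\delta_iW$. For $l\ne i$, maximality gives $d(x')\le d(x)$. Hence
$$c_l(x',a)(e^{d(x')}-1)-c_l(x,a)(e^{d(x)}-1)\le K\alpha\,\delta_ic_l.$$
The terms with $l=i$ contribute at most $K\alpha$. By (9) and (10), $D^+\delta_iW\le\varepsilon+K\alpha$.

*Second differences.* Choose configurations $x_{00},x_{10},x_{01},x_{11}$, where the first index changes $x_i$ and the second changes $x_j$, such that
$$W_{11}-W_{10}-W_{01}+W_{00}=\delta_{ij}W.$$
Fix $l\notin\{i,j\}$ and $a$, and write $c=c_l(\cdot,a)$ and $E=e^d-1$. The mixed difference of $cE$ equals
$$\begin{aligned}&c_{11}(E_{11}-E_{10}-E_{01}+E_{00})+(c_{11}-c_{10})(E_{10}-E_{00})\\&\quad+(c_{11}-c_{01})(E_{01}-E_{00})+(c_{11}-c_{10}-c_{01}+c_{00})E_{00}.\end{aligned}$$
Maximality gives $d_{11}\le d_{10}+d_{01}-d_{00}$, and so
$$E_{11}-E_{10}-E_{01}+E_{00}\le e^{d_{00}}(e^{d_{10}-d_{00}}-1)(e^{d_{01}-d_{00}}-1).$$
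The mixed difference is therefore at most
$$K\big(\delta_{il}W\,\delta_{jl}W+\delta_jc_l\,\delta_{il}W+\delta_ic_l\,\delta_{jl}W+\alpha\,\delta_{ij}c_l\big).$$

For $l=i$, it is at most $2\delta_j(cE)\le K(\alpha\,\delta_jc_i+\delta_{ij}W)$. For $l=j$, it is at most $K(\alpha\,\delta_ic_j+\delta_{ij}W)$. Summing over $l,a$ and $j$, and using (9) and (10), we find
$$D^+\sum_{j\ne i}\delta_{ij}W\le\varepsilon+K(\beta^2+\beta+\alpha).$$

Thus $D^+(\alpha+\beta)\le2\varepsilon+K(\alpha+\beta)$. Grönwall's inequality gives $\alpha+\beta\le2e^K\varepsilon$ on the initial interval. For small $\varepsilon$ this bound is below 1, so the interval is all of $[0,1]$. $\square$

## Appendix B: Proof of Lemma 4

Put $k=|\gamma|$ and $T=T_\gamma$. Fix the variables outside $T$, and let $\pi$ be the conditional measure on $T$.

Assign to each variable of $T$ the least $t$ such that $I_t$ contains its nearest point in $U_\gamma$. Each index is assigned to at most $K$ variables, and two variables of $T$ in a common factor have indices differing by at most 1. Order $T$ by index, as $l_1,l_2,\dots$. At most $K$ factors then connect an initial segment of this order with the rest of $T$.

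For configurations $x,y$ on $T$, let $z^j$ agree with $y$ on the first $j$ variables and with $x$ elsewhere. Let $\bar z^j$ be the complementary configuration. The map $(x,y)\mapsto(z^j,\bar z^j)$ is a bijection, and $\pi(x)\pi(y)\le K\pi(z^j)\pi(\bar z^j)$. By the Cauchy–Schwarz inequality,
$$\operatorname{Var}_\pi F\le\frac{|T|}2\sum_j\sum_{x,y}\pi(x)\pi(y)\big(F(z^j)-F(z^{j-1})\big)^2\le Kk\sum_{l\in T}E_\pi(F-Q_lF)^2.$$
In the last step we used that $z^j$ and $z^{j-1}$ differ only at $l_j$, and that conditional probabilities are at least $1/K$.

The operator $D=\sum_{l\in T}(\mathrm{Id}-Q_l)$ thus has spectral gap at least $1/(Kk)$. Also $\min\pi\ge e^{-Kk}$ and $E_\pi g_\gamma=0$. Therefore
$$\|e^{-tD}g_\gamma\|_\infty\le\min\{1,\ e^{Kk-t/(Kk)}\}\,\|g_\gamma\|_\infty.$$
The function $\chi_\gamma=\int_0^\infty e^{-tD}g_\gamma\,dt$ satisfies $D\chi_\gamma=g_\gamma$ and $\|\chi_\gamma\|_\infty\le Kk^2\|g_\gamma\|_\infty\le Kk^2\omega(\gamma)$. It depends only on the variables in $Y_\gamma$, and it is continuous in $s$. $\square$
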